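\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand\chb{{\rm Dome}(\Omega)}
\newcommand\rs{\hat{\mathbb{C}}}
\newcommand\Ht{\mathbb{H}^3}
\newcommand\Hp{\mathbb{H}^2}

\title[The $K=2$ conjecture for lengths]{Thurston's $K=2$ conjecture for lengths on boundaries of convex hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the nearest point retraction from a simply connected hyperbolic domain to the boundary of the convex hull of its complement has a conformally natural $1.86$-Lipschitz homotopy inverse. The constant cannot be lowered to $1.76$. Together with a theorem of Epstein, Marden and Markovic, this shows that the length of a curve on an incompressible component of the conformal boundary of a hyperbolic 3-manifold is within a factor of $2$ of its length on the boundary of the convex core. Thus Thurston's $K=2$ conjecture, which is known to fail for quasiconformal dilatation, holds for lengths.
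\end{abstract}

\maketitle

\section{Introduction}

A simply connected hyperbolic domain $\Omega\subset\rs$ determines two hyperbolic planes. One is $\Omega$ with its Poincar\'e metric. The other is the boundary $\chb$ of the convex hull of $\rs-\Omega$ in $\Ht$, with its path metric. The two are related by the nearest point retraction $r:\Omega\to\chb$. Sullivan \cite{sullivan,EM87} proved that, for a universal constant $K$, one may replace $r$ by a $K$-bilipschitz homeomorphism with the same boundary values. In particular, a M\"obius transformation which preserves $\Omega$ has comparable translation lengths on $\Omega$ and on $\chb$. Thurston \cite{ThII} suggested that the best constant should be $2$, which is the ratio of the translation lengths when $\Omega$ is the plane slit along a ray.

This suggestion became known as the $K=2$ conjecture. One may read it as a statement about dilatation, about lengths, or about bilipschitz constants. The statement about dilatation is false. Epstein, Marden and Markovic \cite{EMM} disproved its equivariant form, and Epstein and Markovic \cite{EM} showed that the dilatation must sometimes exceed $2.1$ even if equivariance is not required. Half of the statement about lengths is known, since $r$ is $2$-Lipschitz \cite{EMM}. In this paper we prove the other half.

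\begin{theorem}
\label{main}
There is a universal constant $L_0$ such that, if $\Omega\subset\rs$ is a simply connected hyperbolic domain and $z,w\in\Omega$, then
$$d_\Omega(z,w)\le L\ d_{\chb}(r(z),r(w))+L_0,$$
where
$$L=\frac{\pi\sqrt{\pi^2-4}}{4\cosh^{-1}(\pi/2)}\approx 1.8596.$$
\end{theorem}

Bishop \cite{bishop-bowen} obtained an inequality of this form with unspecified constants. Bridgeman and Canary \cite{BC10} proved it with multiplicative constant $1+\pi/\sinh^{-1}(1)\approx 4.56$, following Bridgeman's bounds on average bending \cite{bridgeman98,bridgeman03}. The explicit bounds come from the fact that an arc on $\chb$ of length $\ell$ and total bending $i$ has a pre-image of Poincar\'e length at most $\ell+i$ (see McMullen \cite{mcmullen}). The bending estimates were later refined by Bridgeman, Canary and Yarmola \cite{BCY}. However, no bound on $\ell+i$ can yield the constant $2$, because the long range value of $i/\ell$ is about $0.98\,\pi/2$ for one of the spirals in \cite{EM}. We estimate a Dirichlet integral instead of the length of a path, and thereby replace $\ell+i$ by a substantially smaller quantity.

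The additive constant can be removed by passing to an inverse map. A map between $\Omega$ and $\chb$ is called {\em conformally natural} if it commutes with every M\"obius transformation preserving $\Omega$.

\begin{theorem}
\label{inverse}
If $\Omega\subset\rs$ is a simply connected hyperbolic domain, then there is a conformally natural $1.86$-Lipschitz map $\phi:\chb\to\Omega$ such that $\phi\circ r$ lies within a universal distance of the identity.
\end{theorem}

Logarithmic spirals show that these constants are within six percent of the best possible.

\begin{prop}
\label{spiral}
Theorems \ref{main} and \ref{inverse} both become false if the multiplicative constant is replaced by $1.76$.
\end{prop}

The status of the different readings of the conjecture is recorded below. We do not determine the optimal constant in the second row, and we do not decide the question in the last row.

\begin{center}
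{\small
\begin{tabular}{|l|l|l|}
\hline
Quantity & Optimal constant & Reference\\
\hline
Lipschitz constant, $\Omega\to\chb$ & $2$ & \cite{EMM}\\
\hline
Lipschitz constant, $\chb\to\Omega$ & between $1.76$ and $1.86$ & Thm. \ref{inverse}, Prop. \ref{spiral}\\
\hline
ratio of lengths, in either order & $2$ & \cite{EMM}, Thm. \ref{main}\\
\hline
quasiconformal dilatation & greater than $2.1$ & \cite{EM}\\
\hline
bilipschitz constant of a single map & at least $2$ & equality is open\\
\hline
\end{tabular}
}
\end{center}

\medskip

Thurston's question arose in the study of hyperbolic 3-manifolds. Let $S$ be an incompressible component of the conformal boundary of $N=\Ht/\Gamma$, where $\Gamma$ is non-elementary. Then $S$ is the quotient of a simply connected component $\Omega$ of the domain of discontinuity by its stabilizer. The quotient $S'$ of $\chb$ by the same group is the boundary component of the convex core which faces $S$. The retraction descends to a homotopy equivalence $\bar r:S\to S'$, which we use to identify homotopy classes of curves.

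\begin{corollary}
\label{lengths}
If $S$ is an incompressible component of the conformal boundary of a hyperbolic 3-manifold, and $S'$ is the corresponding boundary component of the convex core, then
$$\frac12\ l_{S'}(\gamma)\le l_S(\gamma)\le L\ l_{S'}(\gamma)$$
for every homotopy class $\gamma$ of closed curves. Moreover, $\bar r$ has a $1.86$-Lipschitz homotopy inverse.
\end{corollary}

No finiteness assumption on $S$ or $N$ is needed. If $S$ is closed, the corollary says that the distance between $S$ and $S'$ in Thurston's asymmetric metric \cite{stretch} is at most $\log 2$ in both directions.

\bigskip\noindent{\bf Outline of paper:}
Section 2 describes the retraction when $\Omega$ is a finite union of round disks, and Section 3 contains the approximation lemma which reduces Theorem \ref{main} to this case. In Section 4 we show that, given a geodesic arc $\alpha$ on the dome, one may shrink $\Omega$ so as to remove every edge which $\alpha$ does not cross. In Section 5 we bound the bending along $\alpha$ by following the visual area of the part of the sphere not yet covered by its support disks.

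Section 6 bounds distance in $\Omega$ by the energy of a function of the signed distance to $\alpha$ on the dome. This energy is controlled by a linear combination of length and bending, with coefficients that depend on the function. We make the best choice of function in Section 7 and obtain Theorem \ref{main}. Theorem \ref{inverse} and Corollary \ref{lengths} are deduced in Section 8, and Proposition \ref{spiral} is proved in Section 9.

\section{The nearest point retraction and finitely bent domains}

Throughout, $\Omega$ is a simply connected domain in $\rs$ whose complement has more than one point, and $d_\Omega$ is its Poincar\'e distance, of curvature $-1$. Let $C$ be the convex hull of $\rs-\Omega$ in $\Ht$. Its boundary $\chb$ is isometric to $\Hp$ in its path metric \cite{EM87}. The set $C$ has non-empty interior unless $\rs-\Omega$ is a circular arc. In that case we call $\Omega$ a {\em slit plane}; then $C$ is a half-plane and $\chb$ is understood to be its double.

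Each support plane $P$ of $C$ cuts off a round open disk $D\subset\Omega$, and $P\cap C$ is the convex hull of $\partial D-\Omega$. Every $z\in\Omega$ is the endpoint of exactly one geodesic ray which starts on $\chb$ and is an outward normal to a support plane there. The initial point of this ray is $r(z)$. Equivalently, $r(z)$ is the unique point of $C$ which minimizes a Busemann function based at $z$. The map $r$ is continuous, onto and conformally natural \cite{EM87}.

We will need to know in advance that $r$ is a uniform quasi-isometry. The first inequality below is due to Epstein, Marden and Markovic \cite{EMM}, and the second to Bridgeman and Canary \cite[Corollary 1.3]{BC10}.

\begin{theorem}
\label{known}
For all $z,w\in\Omega$,
$$\frac12\ d_{\chb}(r(z),r(w))\le d_\Omega(z,w)\le 4.57\ d_{\chb}(r(z),r(w))+8.05.$$
\end{theorem}

We say that $\Omega$ is {\em finitely bent} if it is a union of finitely many round disks and its complement has non-empty interior. Such domains were used by Bishop \cite{bishop-explicit}. The following description of the retraction is standard; compare \cite[Lemma 5.1]{BC10}.

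\begin{lemma}
\label{structure}
If $\Omega$ is finitely bent, then $\chb$ is a union of finitely many totally geodesic faces. They meet along finitely many disjoint complete geodesics, called edges, with exterior dihedral angles in $(0,\pi)$. Moreover:
\begin{enumerate}
\item Let $F$ be a face, with support plane $P$ and disk $D$. On the pre-image of the interior of $F$, the map $r$ is the restriction of an isometry from $D$, with its Poincar\'e metric, to $P$.
\item Let $e$ be an edge with exterior angle $\theta$. One may normalize so that $e$ joins $0$ to $\infty$ and the disks of the two adjacent faces are
$$D_-=\{|\arg z|<\pi/2\}\qquad\mbox{and}\qquad D_+=\{|\arg z-\theta|<\pi/2\}.$$
Then $r^{-1}(e)$ is the bigon $B_e=\{0\le\arg z\le\theta\}$, and $r$ sends $z\in B_e$ to the point of $e$ at height $|z|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Omega$ as a union of distinct disks $\Delta_1,\ldots,\Delta_k$, and let $V$ be the finite set of points lying on at least two of their boundary circles. Let $D$ be the disk of a support plane. If $\partial D-\Omega$ contains a point $\xi\notin V$, then $\Omega$ agrees with some $\Delta_i$ near $\xi$, so $D\subset\Delta_i$. As $\partial D-\Omega$ contains a second point, $D=\Delta_i$. Hence every support plane meets $C$ either in the hull of a subset of $V$ or in the hull of some $\partial\Delta_i-\Omega$, which is a finite union of arcs and points. This proves finiteness. The angles are less than $\pi$ because $C$ has interior.

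Statement (1) follows from the description of $r$ by normal rays. In (2), the support planes along $e$ have disks $\{|\arg z-\varphi|<\pi/2\}$, where $0\le\varphi\le\theta$. The outward normal to such a plane at the point of $e$ of height $y$ ends at $ye^{i\varphi}$.
\end{proof}

Statements (1) and (2) also hold for a slit plane, whose dome has two faces and one edge, with $\theta=\pi$.

\section{Finite approximations}

We approximate $\Omega$ from within, so that the approximating domains remain simply connected.

\begin{lemma}
\label{approx}
If $\Omega$ is not a slit plane, then it is the union of an increasing sequence of finitely bent domains $\Omega_n$, whose retractions $r_n$ satisfy
$$\limsup_{n\to\infty} d_{{\rm Dome}(\Omega_n)}(r_n(z),r_n(w))\le d_{\chb}(r(z),r(w))$$
for all $z,w\in\Omega$.
\end{lemma}

\begin{proof}
Given a compact connected set in $\Omega$, cover it by finitely many round disks which meet it and have closure in $\Omega$. The complement of their union has finitely many components. One of them, $X$, contains a neighborhood of the connected set $\rs-\Omega$. The others are compact subsets of $\rs-X$ and can be covered by finitely many disks in $\rs-X$. So $\rs-X$ is finitely bent and relatively compact in $\Omega$. Repeating this construction gives an increasing exhaustion $\{\Omega_n\}$.

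The convex hulls $C_n$ of $\rs-\Omega_n$ decrease to $C$. If $z\in\Omega_n$, then a Busemann function based at $z$ has compact sublevel sets in $C_n$. Since its minimizer on $C$ is unique, $r_n(z)\to r(z)$.

Let $\alpha$ be the geodesic arc on $\chb$ from $r(z)$ to $r(w)$, and let $\ell$ be its length. Work in the Klein model with the origin in the interior of $C$. For small $\epsilon>0$, the dilated path $(1+\epsilon)\alpha$ lies in $\Ht-C$, and its length tends to $\ell$ as $\epsilon\to0$. Let $p$ be the point at distance $\epsilon$ from $r(z)$ on the ray towards $z$. Both $p$ and $(1+\epsilon)r(z)$ lie strictly beyond the support plane normal to this ray, so the segment between them misses $C$. Define $q$ in the same way using $w$. We obtain a path in $\Ht-C$ from $p$ to $q$, whose length $\ell_\epsilon$ tends to $\ell$.

Now fix $\epsilon$. A compact neighborhood of this path misses $C_n$ for large $n$. Define $p_n$ and $q_n$ like $p$ and $q$, using $r_n$ in place of $r$. They converge to $p$ and $q$, so they can be joined in $\Ht-C_n$ by paths whose lengths tend to $\ell_\epsilon$. Nearest point projection to $C_n$ does not increase length, and it takes such a path to a path on ${\rm Dome}(\Omega_n)$ from $r_n(z)$ to $r_n(w)$. Let $n\to\infty$ and then $\epsilon\to0$.
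\end{proof}

\section{Chains of disks}
\label{chains}

Suppose that $\Omega$ is finitely bent and that $\alpha$ is a geodesic arc on $\chb$ whose endpoints lie in the interiors of faces. Let $e_1,\ldots,e_n$ be the edges which $\alpha$ crosses, in order, and let $\theta_1,\ldots,\theta_n$ be their exterior angles. The edges are distinct, since $\chb$ is a hyperbolic plane. The {\em intersection number} of $\alpha$ is
$$i(\alpha)=\theta_1+\cdots+\theta_n.$$
Let $F_0,\ldots,F_n$ be the faces which $\alpha$ meets, with support planes $P_j$ and disks $D_j$. The {\em chain} of $\alpha$ is the subdomain
$$U=D_0\cup\cdots\cup D_n.$$

\begin{lemma}
\label{chain}
With the notation above:
\begin{enumerate}
\item For each $j\ge1$, the set $D_j-D_{j-1}$ is disjoint from $D_0\cup\cdots\cup D_{j-1}$.
\item The domain $U$ is simply connected and finitely bent. The faces of its dome lie in $P_0,\ldots,P_n$, and its edges are $e_1,\ldots,e_n$, with angles $\theta_1,\ldots,\theta_n$. The arc $\alpha$ is a geodesic on ${\rm Dome}(U)$.
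\end{enumerate}
\end{lemma}

\begin{proof}
Normalize as in Lemma \ref{structure}, with $e=e_j$, $D_-=D_{j-1}$ and $D_+=D_j$. The ray $c_j=\{\arg z=\theta_j/2\}$ is a crosscut of the simply connected domain $\Omega$, so it divides $\Omega$ into two components. The sectors
$$\{-\pi/2<\arg z<\theta_j/2\}\qquad\mbox{and}\qquad\{\theta_j/2<\arg z<\theta_j+\pi/2\}$$
lie in different components, which we call $\Omega_j^-$ and $\Omega_j^+$ respectively. Since $\theta_j<\pi$,
\begin{equation}
\label{sides}
D_{j-1}-D_j\subset\Omega_j^-\qquad\mbox{and}\qquad D_j-D_{j-1}\subset\Omega_j^+.
\end{equation}
The pre-image of the interior of $F_j$ lies in $\Omega_j^+\cap\Omega_{j+1}^-$ and is adjacent to the disjoint bigons containing $c_j$ and $c_{j+1}$. So $c_{j+1}\subset\Omega_j^+$ and $c_j\subset\Omega_{j+1}^-$. The connected set $c_{j+1}\cup\Omega_{j+1}^+$ therefore misses $c_j$ and lies in $\Omega_j^+$. Thus
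$$\Omega_1^+\supset\Omega_2^+\supset\cdots\supset\Omega_n^+.$$

Suppose that $z\in D_j-D_{j-1}$ lies in $D_k$ for some $k<j-1$, and take the largest such $k$. Then (\ref{sides}) gives both $z\in\Omega_{k+1}^-$ and $z\in\Omega_j^+\subset\Omega_{k+1}^+$, which is impossible. This proves (1).

By (1), each $D_j$ meets the union of its predecessors in the connected set $D_j\cap D_{j-1}$. So $U$ is simply connected, by van Kampen's theorem, and hence is finitely bent.

Let $F_j^*$ be the closed region in $P_j$ which contains $F_j$ and is bounded by $e_j$ and $e_{j+1}$. Its ideal boundary is
$$I_j=\partial D_j-(D_{j-1}\cup D_{j+1}).$$
(Undefined edges and disks are omitted when $j=0$ or $j=n$.) We claim that $I_j$ misses $U$. Suppose that $\xi\in I_j$ lies in $D_k$ with $k>j$, and take the least such $k$. Then $\xi$ lies in the open set $\Omega_k^+\subset\Omega_{j+1}^+$, by (\ref{sides}). But $\partial D_j-D_{j+1}$ is contained in the closure of $D_j-D_{j+1}\subset\Omega_{j+1}^-$, which is a contradiction. The case $k<j$ is symmetric.

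It follows that $\partial D_j-U=I_j$, so $F_j^*$ is a face of ${\rm Dome}(U)$. The union of these faces is open and closed in ${\rm Dome}(U)$, so there are no others. The two domes agree near $\alpha$, so $\alpha$ is a geodesic on both.
\end{proof}

\section{Intersection number estimates}

We keep the notation of Section \ref{chains}. For $x\in\Ht$, let $\omega_x$ be the visual measure on $\rs$ as seen from $x$, with total mass $4\pi$. The argument below is similar in spirit to Manselli and Pucci's use of mean width to bound the length of curves of steepest descent \cite{MP}.

\begin{lemma}
\label{bending}
If $\alpha$ has length $\ell$, then
$$i(\alpha)\le\frac{\pi}{2}\,\ell+\pi.$$
\end{lemma}

\begin{proof}
Parameterize $\alpha$ by arc length $s\in[0,\ell]$. Let $V_j=\rs-(D_0\cup\cdots\cup D_j)$, and set
$$A(s)=\omega_{\alpha(s)}(V_j)$$
while $\alpha(s)$ is in the interior of $F_j$. Then $A(0)=2\pi$ and $A(\ell)\ge0$.

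Lemma \ref{chain}(1) gives $V_{j-1}-V_j=D_j-D_{j-1}$. Seen from a point of $e_j$, this set is a lune of angle $\theta_j$ with antipodal vertices. So $A$ drops by exactly $2\theta_j$ when $\alpha$ crosses $e_j$.

Between crossings, the formula for the Poisson kernel of $\Ht$ gives
$$A'(s)=\int_{V_j}2\cos\psi(\xi)\,d\omega_{\alpha(s)}(\xi),$$
where $\psi(\xi)$ is the angle between $\alpha'(s)$ and the ray from $\alpha(s)$ to $\xi$. Seen from $\alpha(s)\in P_j$, the set $\rs-D_j$ is a hemisphere which contains $V_j$ and has the direction $\alpha'(s)$ on its boundary. The integrand is positive on half of this hemisphere. The integral of $\cos\psi$ over that half is the area $\pi/2$ of half of a unit disk. Hence $A'(s)\le\pi$, and
$$0\le A(\ell)\le 2\pi+\pi\ell-2\,i(\alpha).\qedhere$$
\end{proof}

\section{Energy estimates}

Let $\Omega$ be any simply connected hyperbolic domain, and let $z,w\in\Omega$ with $r(z)\ne r(w)$. Let $\alpha$ be the geodesic arc on $\chb$ from $r(z)$ to $r(w)$, of length $\ell$. Choose Fermi coordinates $(s,t)\in\mathbb{R}^2$ on $\chb$, so that the metric is
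$$\cosh^2t\ ds^2+dt^2$$
and $\alpha$ runs from $(0,0)$ to $(\ell,0)$. We regard $s$ and $t$ as functions on $\Omega$ by composing with $r$.

A {\em profile} is a smooth increasing function $h:\mathbb{R}\to(0,1)$ with $h(-\infty)=0$ and $h(+\infty)=1$. Its {\em energy} is the conformally invariant Dirichlet integral
$$E(h)=\int_{\{0<s<\ell\}}|\nabla (h\circ t)|^2,$$
taken over a subset of $\Omega$. The function $h\circ t$ is locally Lipschitz, by Theorem \ref{known}.

Our first estimate is the length-area argument of Ahlfors' distortion theorem \cite{ahlfors}.

\begin{lemma}
\label{distance}
There is a universal constant $c$ such that, for every profile $h$,
$$d_\Omega(z,w)\le\pi E(h)+c.$$
\end{lemma}

\begin{proof}
By Theorem \ref{known}, $r$ is a quasi-isometry of hyperbolic planes with universal constants. It therefore extends to a homeomorphism of their circles at infinity. Identify $\Omega$ conformally with the strip $\{|{\rm Im}\,\zeta|<\pi/2\}$, so that the ends $\pm\infty$ of the strip correspond to the ends $s=\pm\infty$ of the geodesic $\{t=0\}$ on $\chb$. The real axis is a unit speed geodesic in $\Omega$, and $\zeta\mapsto{\rm Re}\,\zeta$ is the orthogonal projection to it.

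A quasi-isometry of hyperbolic planes takes each geodesic to within bounded Hausdorff distance of a geodesic, and commutes up to bounded error with the orthogonal projections to these geodesics. So there is a universal constant $c_1$ such that $z$ and $w$ lie within $c_1$ of the real axis,
$$|s(\zeta)-s({\rm Re}\,\zeta)|\le c_1\qquad\mbox{and}\qquad s(x')-s(x)\ge\frac{x'-x}{c_1}-c_1$$
for all $\zeta\in\Omega$ and all real $x<x'$. Consequently there is a universal constant $c_2$ such that
$${\rm Re}\,\zeta'\ge{\rm Re}\,\zeta+c_2\quad\Longrightarrow\quad s(\zeta')>s(\zeta).$$
Since $s(z)=0$ and $s(w)=\ell$, we have ${\rm Re}\,w-{\rm Re}\,z>-c_2$. Furthermore, every vertical segment $\{{\rm Re}\,\zeta=x\}$ with ${\rm Re}\,z+c_2<x<{\rm Re}\,w-c_2$ lies in $\{0<s<\ell\}$.

The two ends of such a segment correspond to ideal points of $\chb$ on opposite sides of $\{t=0\}$. So $h\circ t$ tends to $0$ at one end and to $1$ at the other. The segment has Euclidean length $\pi$, so by the Cauchy-Schwarz inequality the Euclidean integral of $|\nabla(h\circ t)|^2$ along it is at least $1/\pi$, for almost every $x$. Integrating in $x$ yields
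$$|{\rm Re}\,w-{\rm Re}\,z|\le\pi E(h)+2c_2.$$
We may take $c=2c_1+2c_2$.
\end{proof}

The second estimate is the reason for passing to a chain. Edges which $\alpha$ does not cross would add to the energy without adding to $i(\alpha)$.

\begin{lemma}
\label{energy}
Suppose that $\Omega$ is finitely bent or is a slit plane, that the endpoints of $\alpha$ lie in the interiors of faces, and that $\alpha$ crosses every edge. Then, for every profile $h$,
$$E(h)\le\int_{-\infty}^{\infty}h'(t)^2\left(\ell\cosh t+i(\alpha)\right)dt.$$
\end{lemma}

\begin{proof}
By Lemma \ref{structure}(1), $r$ is conformal and injective over the interiors of the faces. Their total contribution to $E(h)$ is therefore the energy of $h(t)$ on the region $\{0<s<\ell\}$ of $\chb$, namely
$$\ell\int_{-\infty}^\infty h'(t)^2\cosh t\ dt.$$

Let $e$ be an edge with angle $\theta$. In the normalization of Lemma \ref{structure}(2), the logarithm maps $B_e$ conformally onto the strip $\{\sigma+i\varphi\ |\ 0\le\varphi\le\theta\}$. The retraction becomes the projection to $\sigma$, which is an arc length parameter on $e$. If $e$ crosses $\alpha$ at $\sigma=\sigma_0$ with angle $\psi$, then along $e$
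$$\sinh t=\pm\sin\psi\,\sinh(\sigma-\sigma_0).$$
So $t$ is a monotone function of $\sigma$, and $|dt/d\sigma|\le1$. The contribution of $B_e$ is thus at most
$$\theta\int_{-\infty}^\infty h'(t(\sigma))^2\left(\frac{dt}{d\sigma}\right)^2d\sigma\le\theta\int_{-\infty}^\infty h'(t)^2\,dt.$$
Summing over the edges completes the proof.
\end{proof}

\section{The proof of Theorem \ref{main}}

It remains to choose the profile and assemble the estimates.

\medskip\noindent
{\bf Theorem \ref{main}.}
{\em There is a universal constant $L_0$ such that, if $\Omega\subset\rs$ is a simply connected hyperbolic domain and $z,w\in\Omega$, then
$$d_\Omega(z,w)\le L\ d_{\chb}(r(z),r(w))+L_0.$$}

\begin{proof}
Since $\int_{-\infty}^\infty(\cosh t+\cosh a)^{-1}dt=2a/\sinh a$, we have
$$\int_{-\infty}^\infty\frac{dt}{\cosh t+\pi/2}=\frac{4\cosh^{-1}(\pi/2)}{\sqrt{\pi^2-4}}=\frac{\pi}{L}.$$
So there is a profile $h$ with
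$$h'(t)=\frac{L}{\pi(\cosh t+\pi/2)}.$$
Whenever $i(\alpha)\le\frac\pi2\ell+\pi$, this profile satisfies
\begin{equation}
\label{profile}
\int h'(t)^2\left(\ell\cosh t+i(\alpha)\right)dt\le(\ell+2)\int h'(t)^2\left(\cosh t+\frac\pi2\right)dt=\frac{L(\ell+2)}{\pi}.
\end{equation}

Suppose first that $\Omega$ is finitely bent and that $r(z)$ and $r(w)$ are distinct points in the interiors of faces. Let $\alpha$ be the geodesic arc between them, $\ell$ its length and $U$ its chain. By Lemma \ref{chain}, $\alpha$ is a geodesic on ${\rm Dome}(U)$ which crosses every edge, and its intersection number is unchanged. The points $z$ and $w$ are the ends of the outward normals to $P_0$ and $P_n$ at the endpoints of $\alpha$, so the retraction of $U$ also takes them to these endpoints. Apply Lemmas \ref{distance} and \ref{energy} to $U$. Using the Schwarz lemma, Lemma \ref{bending} and (\ref{profile}), we find that
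\begin{equation}
\label{finitecase}
d_\Omega(z,w)\le d_U(z,w)\le L(\ell+2)+c.
\end{equation}

The same bound on $d_\Omega(z,w)$ holds for a slit plane. If $\alpha$ crosses the edge, then $i(\alpha)=\pi$ and we argue as above with $U=\Omega$. If it does not, then $d_\Omega(z,w)\le\ell$ by Lemma \ref{structure}(1) and the Schwarz lemma.

Next, let $z$ and $w$ be arbitrary points of a finitely bent domain or a slit plane. Choose $z'$ and $w'$ so that $r(z')$ and $r(w')$ are distinct, lie in the interiors of faces, and are arbitrarily close to $r(z)$ and $r(w)$. Theorem \ref{known} gives $d_\Omega(z,z')\le9$ and $d_\Omega(w,w')\le9$. So (\ref{finitecase}) implies the theorem for these domains, with $L_0=2L+c+18$.

Finally, if $\Omega$ is any other domain, let $\Omega_n$ be as in Lemma \ref{approx}. For large $n$,
$$d_\Omega(z,w)\le d_{\Omega_n}(z,w)\le L\ d_{{\rm Dome}(\Omega_n)}(r_n(z),r_n(w))+L_0,$$
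and the theorem follows on letting $n\to\infty$.
\end{proof}

\section{Consequences of Theorem \ref{main}}

We use two facts about the hyperbolic plane. The first is the Kirszbraun-Valentine theorem: if $M\ge1$, then every $M$-Lipschitz map from a subset of $\Hp$ to $\Hp$ extends to an $M$-Lipschitz map on all of $\Hp$. (Apply Lang and Schroeder \cite[Theorem A]{LS} after scaling the metric of the source by $M$.) The second is that barycenters contract: if $X$ and $Y$ are bounded random points of $\Hp$, then the distance between the barycenters of their laws is at most the expected value of $d(X,Y)$ (see Sturm \cite[Theorem 6.3]{sturm}).

Guéritaud and Kassel \cite{GK} developed an equivariant extension theory for geometrically finite groups. In order to treat all groups at once, we average a random extension, a device familiar from the work of Lee and Naor \cite{LN}.

\medskip\noindent
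{\bf Theorem \ref{inverse}.}
{\em If $\Omega\subset\rs$ is a simply connected hyperbolic domain, then there is a conformally natural $1.86$-Lipschitz map $\phi:\chb\to\Omega$ such that $\phi\circ r$ lies within a universal distance of the identity.}

\begin{proof}
Let $M=1.86$, so that $M>L$, and write $d$ for the distance on $\chb$. By Theorem \ref{main}, each fiber $r^{-1}(x)$ is a non-empty compact set of diameter at most $L_0$. Let $f(x)$ be its circumcenter in $\Omega$. The map $f$ is conformally natural, and it is Borel because the fibers vary upper semicontinuously. It satisfies
\begin{equation}
\label{coarse}
d_\Omega(f(x),f(y))\le L\,d(x,y)+3L_0.
\end{equation}
Define universal constants
$$R_0=\frac{3L_0}{M-L},\qquad B=2MR_0+3L_0,\qquad R=\frac{3L_0+2B}{M-L}.$$

Take a Poisson process of unit intensity on $\chb$ and keep those of its points which have no other point of the process within distance $R$. Let $Z_1,Z_2,\ldots$ be independent copies of this random $R$-separated set. Their joint law is invariant under isometries. A given non-empty open set meets $Z_1$ with positive probability, so $\bigcup Z_j$ is almost surely dense.

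Build a set $Y_0$ by adding, for $j=1,2,\ldots$ in turn, all points of $Z_j$ at distance at least $R_0$ from the points added at earlier steps. Then $Y_0$ is $R_0$-separated, and every point of $\chb$ lies within $R_0$ of it. By (\ref{coarse}), the restriction $g$ of $f$ to $Y_0$ is $M$-Lipschitz.

Suppose that $g$ has been extended to an $M$-Lipschitz map on $Y_{j-1}=Y_0\cup Z_1\cup\cdots\cup Z_{j-1}$. For $x\in Z_j-Y_{j-1}$, the set
$$\{z\in\Omega\ |\ d_\Omega(z,g(y))\le M\,d(x,y)\mbox{ for all }y\in Y_{j-1}\}$$
is compact and convex, and it is non-empty by the Kirszbraun-Valentine theorem. Let $g(x)$ be its point nearest to $f(x)$. Comparison with a point of $Y_0$ within $R_0$ of $x$ shows that $d_\Omega(g(x),f(x))\le B$. If $x$ and $x'$ are two such new points, then $d(x,x')\ge R$, so
$$d_\Omega(g(x),g(x'))\le L\,d(x,x')+3L_0+2B\le M\,d(x,x').$$
Thus $g$ is $M$-Lipschitz on $Y_j$.

By induction and density, we obtain a random $M$-Lipschitz map $g:\chb\to\Omega$. The same comparison shows that it is everywhere within $B$ of $f$. Each value $g(x)$ is a Borel function of the sequence $(Z_j)$. The construction involves no further choices, so the law of $g$ is invariant under conjugation by every M\"obius transformation preserving $\Omega$.

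Let $\phi(x)$ be the barycenter of the law of $g(x)$. Then $\phi$ is conformally natural. Since barycenters contract, it is $M$-Lipschitz and within $B$ of $f$. In particular, $d_\Omega(\phi(r(z)),z)\le B+L_0$ for all $z\in\Omega$.
\end{proof}

We now pass to the quotient.

\medskip\noindent
{\bf Corollary \ref{lengths}.}
{\em If $S$ is an incompressible component of the conformal boundary of a hyperbolic 3-manifold, and $S'$ is the corresponding boundary component of the convex core, then
$$\frac12\ l_{S'}(\gamma)\le l_S(\gamma)\le L\ l_{S'}(\gamma)$$
for every homotopy class $\gamma$ of closed curves. Moreover, $\bar r$ has a $1.86$-Lipschitz homotopy inverse.}

\begin{proof}
Regard $\gamma$ as an element of the stabilizer of $\Omega$. The two lengths are its translation lengths on $\Omega$ and on $\chb$. Apply Theorem \ref{main} and the first inequality of Theorem \ref{known} with $w=\gamma^n(z)$, divide by $n$, and let $n\to\infty$. The map $\phi$ of Theorem \ref{inverse} descends to the required homotopy inverse.
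\end{proof}

\noindent{\bf Remark:}
The same argument applies to any M\"obius transformation preserving a simply connected hyperbolic domain. If $\lambda>1$, then $z\mapsto\lambda z$ has translation length $\frac12\log\lambda$ on $\mathbb{C}-[0,\infty)$ and $\log\lambda$ on its dome. So $2$ is the least constant which bounds the ratio of translation lengths in both orders.

\section{Logarithmic spirals}

The domains in this section belong to the family studied by Epstein and Markovic \cite{EM}. We only need an upper bound for distances on the dome, and for this it is enough to exhibit one large round disk in the domain.

\medskip\noindent
{\bf Proposition \ref{spiral}.}
{\em Theorems \ref{main} and \ref{inverse} both become false if the multiplicative constant is replaced by $1.76$.}

\begin{proof}
Let $m=2.586$. The exponential map takes the strip
$$\Sigma=\{u+iv\ |\ |v+mu|<\pi\}$$
conformally onto the complement $\Omega$ of a logarithmic spiral, which is invariant under $\gamma_t(z)=e^{(1-im)t}z$. The strip has width $2\pi/\sqrt{1+m^2}$, and $\gamma_t$ translates its center line at Euclidean speed $\sqrt{1+m^2}$. Hence, for $t>0$,
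$$d_\Omega(1,\gamma_t(1))=\frac{1+m^2}{2}\,t>3.843\,t.$$

Let $u_0=\log3$, $v_0=\tan^{-1}(\frac{4}{5m})$ and $a=\frac35\cos v_0$. Then $v_0<0.3001$ and $a^2<0.3286$. The round disk
$$D=\{z\ |\ a(|z|^2+1)<2\,{\rm Re}\,z\}$$
is the image under the exponential map of the convex, centrally symmetric set
$$\{u+iv\ |\ a\cosh u<\cos v,\ |v|<\pi/2\}.$$
The point $u_0+iv_0$ lies on the boundary of this set. The outward normal there is $(a\sinh u_0,\sin v_0)$, which is a positive multiple of $(m,1)$. So on this set
$$|v+mu|\le v_0+m\log3<0.3001+2.8411<\pi,$$
and therefore $D\subset\Omega$.

In the upper half-space, the point $p=(a,0,\sqrt{1-a^2})$ lies on the hemisphere over $D$. So $p$, and with it the whole orbit $\gamma_t(p)$, avoids the interior of the convex hull $C$. The orbit has constant hyperbolic speed
$$\sqrt{\frac{1+m^2a^2}{1-a^2}}<2.1824.$$
Its nearest point projection to $C$ is an orbit on $\chb$ whose speed is no greater. It follows that
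$$d_{\chb}(r(1),r(\gamma_t(1)))\le2.1824\,t+O(1).$$
Since $3.843/2.1824>1.76$, the inequality of Theorem \ref{main} fails for large $t$ with the constant $1.76$, whatever the additive constant. A $1.76$-Lipschitz map as in Theorem \ref{inverse} would imply that inequality, so no such map exists.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ahlfors} L.V. Ahlfors, {\em Conformal Invariants}, McGraw-Hill, 1973.

\bibitem{bishop-bowen} C.J. Bishop, ``Divergence groups have the Bowen property,'' {\em Ann. of Math.} {\bf 154} (2001), 205--217.

\bibitem{bishop-explicit} C.J. Bishop, ``An explicit constant for Sullivan's convex hull theorem,'' in {\em In the Tradition of Ahlfors and Bers, III}, Contemp. Math. {\bf 355}, Amer. Math. Soc., 2004, 41--69.

\bibitem{bridgeman98} M. Bridgeman, ``Average bending of convex pleated planes in hyperbolic three-space,'' {\em Invent. Math.} {\bf 132} (1998), 381--391.

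\bibitem{bridgeman03} M. Bridgeman, ``Bounds on the average bending of the convex hull boundary of a Kleinian group,'' {\em Michigan Math. J.} {\bf 51} (2003), 363--378.

\bibitem{BC10} M. Bridgeman and R.D. Canary, ``The Thurston metric on hyperbolic domains and boundaries of convex hulls,'' {\em Geom. Funct. Anal.} {\bf 20} (2010), 1317--1353.

\bibitem{BCY} M. Bridgeman, R.D. Canary and A. Yarmola, ``An improved bound for Sullivan's convex hull theorem,'' {\em Proc. London Math. Soc.} {\bf 112} (2016), 146--168.

\bibitem{EM87} D.B.A. Epstein and A. Marden, ``Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces,'' in {\em Analytical and Geometric Aspects of Hyperbolic Space}, Cambridge University Press, 1987, 113--253.

\bibitem{EMM} D.B.A. Epstein, A. Marden and V. Markovic, ``Quasiconformal homeomorphisms and the convex hull boundary,'' {\em Ann. of Math.} {\bf 159} (2004), 305--336.

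\bibitem{EM} D.B.A. Epstein and V. Markovic, ``The logarithmic spiral: a counterexample to the $K=2$ conjecture,'' {\em Ann. of Math.} {\bf 161} (2005), 925--957.

\bibitem{GK} F. Gu\'eritaud and F. Kassel, ``Maximally stretched laminations on geometrically finite hyperbolic manifolds,'' {\em Geom. Topol.} {\bf 21} (2017), 693--840.

\bibitem{LS} U. Lang and V. Schroeder, ``Kirszbraun's theorem and metric spaces of bounded curvature,'' {\em Geom. Funct. Anal.} {\bf 7} (1997), 535--560.

\bibitem{LN} J.R. Lee and A. Naor, ``Extending Lipschitz functions via random metric partitions,'' {\em Invent. Math.} {\bf 160} (2005), 59--95.

\bibitem{MP} P. Manselli and C. Pucci, ``Maximum length of steepest descent curves for quasi-convex functions,'' {\em Geom. Dedicata} {\bf 38} (1991), 211--227.

\bibitem{mcmullen} C.T. McMullen, ``Complex earthquakes and Teichm\"uller theory,'' {\em J. Amer. Math. Soc.} {\bf 11} (1998), 283--320.

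\bibitem{sturm} K.-T. Sturm, ``Probability measures on metric spaces of nonpositive curvature,'' in {\em Heat Kernels and Analysis on Manifolds, Graphs, and Metric Spaces}, Contemp. Math. {\bf 338}, Amer. Math. Soc., 2003, 357--390.

\bibitem{sullivan} D. Sullivan, ``Travaux de Thurston sur les groupes quasi-fuchsiens et les vari\'et\'es hyperboliques de dimension 3 fibr\'ees sur $S^1$,'' in {\em S\'eminaire Bourbaki 1979/80}, Lecture Notes in Math. {\bf 842}, Springer, 1981, 196--214.

\bibitem{ThII} W.P. Thurston, ``Hyperbolic structures on 3-manifolds, II: Surface groups and 3-manifolds which fiber over the circle,'' preprint, 1986, arXiv:math/9801045.

\bibitem{stretch} W.P. Thurston, ``Minimal stretch maps between hyperbolic surfaces,'' preprint, 1986, arXiv:math/9801039.

\end{thebibliography}

\end{document}
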